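\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mcal}{\mathcal}
\newcommand{\eps}{\varepsilon}

\title{Uniformly klt models are finite in number}
\author{Claude}
\date{Autonomous unpublished manuscript}

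\begin{document}

\begin{abstract}
This paper proves finiteness of uniformly klt ample models for arbitrary divisors, up to isolated rational points of the pseudo-effective boundary, and deduces new cases of termination of flips in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to extend finiteness of models from adjoint divisors to arbitrary divisors, including some that are not big.

Let $X$ be a projective $\Q$-factorial klt variety, write $A_X$ for its log discrepancy function, and let $\eps>0$. An \emph{$\eps$-model} of $X$ is a birational contraction $X\dashrightarrow Y$ to a projective $\Q$-factorial variety such that $A_Y\geq\eps A_X$. For instance, if $(X,\Delta)$ is klt, then there is one $\eps$ such that all varieties occurring in all $(K_X+\Delta)$-MMPs are $\eps$-models. A class in $N^1(X)_\R$ is \emph{rationally pseudo-effective} if it is a convex combination of rational pseudo-effective classes. Every big class has this property.

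\begin{thm}\label{thm:main}
Let $X$ be a projective $\Q$-factorial klt variety and let $\eps>0$. Let $\mcal P\subset N^1(X)_\R$ be a polytope with rationally pseudo-effective vertices, all but finitely many of whose points are big. Then only finitely many $\eps$-models of $X$ are ample models of classes in $\mcal P$.
\end{thm}

The last hypothesis cannot be dropped. In \S\ref{sec:example} I construct a smooth fourfold and a polytope spanned by four effective divisors for which the conclusion fails.

For adjoint divisors $K_X+\Delta+A$ with $A$ ample, finiteness of models is \cite[1.1.5]{BCHM}. It also follows from finite generation of adjoint rings \cite{Laz09}, see \cite{CL13}, and the same deduction works for other divisors once finite generation is assumed \cite{KKL16}. Three obstacles stand in the way of proving Theorem \ref{thm:main} along these lines.

First, the section rings need not be finitely generated, even on a surface. Second, the models are not assumed to come from a $K_X$-negative process, so the cone theorem says nothing about the walls between them. Third, the volume tends to zero at a class which is not big, so it cannot be used to bound Cartier indices as in \cite{HQZ}.

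The remedy is to regard a model as a linear map from $N^1(X)_\R$ to a Banach space of functions on valuations. Convexity makes a sequence of such maps converge on a suitable class. A local argument then shows that the sequence is eventually constant on the rational span of that class, and this allows an induction on rational subspaces of $N^1(X)_\R$. At the boundary the method gives the following result, which has no bigness hypothesis.

\begin{thm}\label{thm:local}
Let $X$ be a projective $\Q$-factorial klt variety, let $\eps>0$, and let $D$ be a rationally pseudo-effective class. Then there is a neighbourhood $U$ of $0$ in $N^1(X)_\R$ with the following property: if $B\in U$ is pseudo-effective, every $\eps$-model which is a nef model of $D+B$ is a nef model of $D$.
\end{thm}

Theorem \ref{thm:main} has the following consequences in every dimension.

\begin{cor}\label{cor:main}
Let $X$, $\eps$ and $\mcal P$ be as in Theorem \ref{thm:main}.
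\begin{enumerate}
\item Let $(X,\Delta)$ be klt. Among the varieties occurring in all $(K_X+\Delta)$-MMPs, only finitely many are ample models of classes in $\mcal P$. In particular, if $\R_+\mcal P$ contains every movable class, then every $(K_X+\Delta)$-MMP terminates.
\item Let $D$ be any rationally pseudo-effective class. A $D$-MMP with scaling of an ample divisor which passes only through $\eps$-models is finite.
\item Assume that $\mcal P$ is rational, and that the classes which have an ample $\eps$-model are dense in $\mcal P$. Then $\mcal P$ is a finite union of rational polytopes $\mcal P_j$ such that all classes in $\mcal P_j$ have a common nef model.
\end{enumerate}
\end{cor}

Two recent papers are closest to this one. Hashizume \cite{Has26} proves that every klt MMP terminates if $\Delta$ or $K_X+\Delta$ is big. His key result \cite[Theorem 1.3]{Has26} is that a set of small modifications is finite if every linear system has log canonical threshold bounded below on them. Theorem \ref{thm:main} assumes a bound only on the singularities of the varieties themselves, together with a condition on the position of their ample classes.

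The preprint \cite{Ope26a} proves existence of minimal models by showing that the canonical MMP with scaling terminates. I rely on its local phase theorem, recalled as Theorem \ref{thm:phase}. I also take from it the idea of bounding a Cartier index by playing a continuum of phases against a countable set of limits, and the use of multiplier ideals to obtain uniform convergence. There the argument is applied to the canonical divisor along one program. Here it is applied to real classes and to unordered sets of models, and it yields equality of b-divisors.

The problem behind this work is termination of arbitrary sequences of flips, and I do not solve it. The appendix explains what remains.

\section{Notation and conventions}\label{sec:notation}

Varieties are normal and defined over $\C$, and I follow the terminology of \cite{KM98}. Throughout, $X$ is a projective $\Q$-factorial klt variety of dimension $n\geq2$; for curves there is nothing to prove. I fix a norm $|\cdot|$ on $N^1(X)_\R$.

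\medskip
\paragraph{\bf Valuations}
Let $\Val$ be the set of valuations $w=m\ord_E$, where $m\in\Z_{>0}$ and $E$ is a prime divisor over $X$. Log discrepancies are extended to $\Val$ by homogeneity. An $\R$-Cartier divisor $G$ on a projective birational model of $X$ has an \emph{order function} $w\mapsto w(G)$.

\begin{dfn}
Let $Y$ be a projective birational model of $X$. A function on $\Val$ is \emph{$Y$-positive} if it is a pointwise limit of order functions of effective $\R$-divisors $E$, each lying on a projective resolution of $Y$, such that $-E$ is nef over $Y$.
\end{dfn}

\paragraph{\bf Models}
A \emph{model} is a birational contraction $f\colon X\dashrightarrow Y$ with $Y$ projective and $\Q$-factorial. Models $f$ and $g$ are identified if $g\circ f^{-1}$ is an isomorphism. For an $\R$-divisor $D$ on $X$, set
$$\phi_f(D)(w)=w(D)-w(f_*D).$$
If $p\colon W\to X$ and $q\colon W\to Y$ resolve $f$, this is the order function of the $q$-exceptional divisor $p^*D-q^*f_*D$. By the negativity lemma \cite[3.39]{KM98} that divisor vanishes when $D\equiv0$. Hence $\phi_f$ and $f_*$ are linear maps on $N^1(X)_\R$.

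\begin{dfn}
A model $f$ is a \emph{nef} (respectively \emph{ample}) \emph{model} of $D$ if $\phi_f(D)\geq0$ and $f_*D$ is nef (respectively ample).
\end{dfn}

\begin{rem}\label{rem:ample}
A class with an ample model is big. If $H$ is ample on $Y$, the negativity lemma shows that $f$ is an ample model of the movable class $p_*q^*H$. Consequently, a nef model of $D$ is an ample model of classes arbitrarily close to $D$.
\end{rem}

\begin{lem}\label{lem:compare}
Let $f\colon X\dashrightarrow Y$ and $g\colon X\dashrightarrow Z$ be models, and assume that $g$ is a nef model of $D$. Then $\phi_g(D)-\phi_f(D)$ is the order function of an effective divisor $E$ such that $-E$ is nef over $Y$. In particular $\phi_g(D)\geq\phi_f(D)$.
\end{lem}
\begin{proof}
Let $p$, $q$, $r$ be the morphisms from a common resolution to $X$, $Y$, $Z$, and put $E=q^*f_*D-r^*g_*D$. Then $-E$ is $q$-nef, and
$$E=(p^*D-r^*g_*D)-(p^*D-q^*f_*D).$$
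The first term is effective and the second is $q$-exceptional. Thus $q_*E\geq0$, and $E\geq0$ by the negativity lemma.
\end{proof}

\paragraph{\bf Reduction to the smooth case}
Let $p\colon W\to X$ be a log resolution. Since $X$ is klt, $A_X\geq cA_W$ for some $c>0$. If $f$ is an $\eps$-model of $X$, then $f\circ p$ is a $c\eps$-model of $W$, and $\phi_{f\circ p}(p^*D)=\phi_f(D)$. Pullback preserves bigness and rational pseudo-effectivity. It is therefore enough to prove Theorems \ref{thm:main} and \ref{thm:local} on $W$.

From now on, except in the proof of Corollary \ref{cor:main}, $X$ is smooth. Then $A_X$ takes positive integer values. For $\psi\colon\Val\to\R$ set
$$\|\psi\|=\sup_{w\in\Val}\frac{|\psi(w)|}{A_X(w)}.$$
Functions of finite norm form a Banach space, and convergence in this space is called \emph{uniform}. Order functions have finite norm: on a resolution $W$ of $X$ every divisor has positive log canonical threshold, and $A_W\leq A_X$.

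\section{Outline of the proof}

The proof passes through three statements. Given a sequence of models $f_i\colon X\dashrightarrow Y_i$, I write $\phi_i$ for $\phi_{f_i}$.

\begin{thmA}
Let $f_i\colon X\dashrightarrow Y_i$ be a sequence of $\eps$-models, let $D\in N^1(X)_\R$, and let $V$ be the smallest rational linear subspace containing $D$. Assume that:
\begin{enumerate}
\item[(i)] $\sup_i\|\phi_i(G)\|<\infty$ for every $G\in V$,
\item[(ii)] $\phi_i(D)$ converges uniformly to a function $\psi$,
\item[(iii)] $\psi-\phi_i(D)$ is $Y_i$-positive for every $i$.
\end{enumerate}
Then for $i\gg0$ we have $\phi_i(D)=\psi$, and $\phi_i|_V$ does not depend on $i$.
\end{thmA}

\begin{thmB}
Let $\mcal F$ be a set of $\eps$-models such that $\sup_{f\in\mcal F}\|\phi_f(G)\|<\infty$ for every $G\in N^1(X)_\R$. Then $\mcal F$ is finite.
\end{thmB}

\begin{thmC}
Let $D$ be rationally pseudo-effective, let $B_i$ be pseudo-effective classes tending to $0$, and let $f_i$ be an $\eps$-model which is a nef model of $D+B_i$. Then $f_i$ is a nef model of $D$ for $i\gg0$.
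\end{thmC}

Section \ref{sec:val} collects the facts about valuations that are needed. Theorem A is proved in \S\ref{sec:stab}, where it is also used to deduce Theorem B. For small maps Theorem B is a special case of \cite[Theorem 1.3]{Has26}; the proof given here is different and allows divisors to be contracted. Theorem C, which is a restatement of Theorem \ref{thm:local}, is proved in \S\ref{sec:boundary}. In \S\ref{sec:finite} I use Theorem C to verify the hypothesis of Theorem B, and this gives Theorem \ref{thm:main}.

\section{Valuations of bounded discrepancy}\label{sec:val}

The following is the local phase assertion of \cite[\S3]{Ope26a}. It is the only recent result on which the proofs depend.

\begin{thm}\label{thm:phase}
Let $o_i\in V_i$ be a sequence of closed points on affine Gorenstein klt varieties of a fixed dimension $n\geq2$. Let $G_i$ be a finite cyclic group acting on $V_i$ and fixing $o_i$, and assume that $\omega_{V_i}$ has a semi-invariant generator near $o_i$. Choose $\gamma_i\in G_i$.

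Then, after passing to a subsequence, there are $C>0$, $\ell\in\Z_{>0}$ and real-valued divisorial valuations $w_i'$ centred at $o_i$ such that $A_{V_i}(w_i')\leq C$ and
$$w_i'(h)\equiv\ell\theta\pmod\Z$$
for every nonzero semi-invariant rational function $h$ on which $\gamma_i$ acts by $e^{2\pi\sqrt{-1}\theta}$.
\end{thm}

I use it in the following form.

\begin{lem}\label{lem:phase}
Let $y_i\in Y_i$ be closed points on $\Q$-factorial klt varieties of dimension $n$. Let $\Gamma_i\subset\Cl(\OO_{Y_i,y_i})$ be finite subgroups and let $\chi_i\colon\Gamma_i\to\R/\Z$ be homomorphisms. After passing to a subsequence, there are $C>0$, $\ell\in\Z_{>0}$ and $\Z$-valued divisorial valuations $w_i$ centred at $y_i$ such that $A_{Y_i}(w_i)\leq C$ and
$$w_i(G)\equiv\ell\chi_i(G)\pmod\Z$$
for every Weil divisor $G$ whose class lies in $\Gamma_i$.

In particular, there is a constant $C_n$ such that every closed point of a $\Q$-factorial klt $n$-fold is the centre of a $\Z$-valued divisorial valuation of log discrepancy at most $C_n$.
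\end{lem}
\begin{proof}
I drop the index $i$. Enlarging $\Gamma$ and extending $\chi$, we may assume that $\Gamma$ contains the class of $K_Y$. Write $\Gamma$ as a direct sum of cyclic groups of orders $r_a$, generated by Weil divisors $G_a$. On an affine neighbourhood of $y$ we have $r_aG_a=\ddiv g_a$. Let $V$ be the normalisation of this neighbourhood in the field obtained by adjoining all $z_a=g_a^{1/r_a}$.

By Kummer theory $V\to Y$ is Galois with group dual to $\Gamma$, and it is \'etale in codimension one. Hence $V$ is klt. A regular semi-invariant with nontrivial character vanishes at every point over $y$, since otherwise a nonzero element of $\Gamma$ would be principal at $y$. So there is a single point $o$ over $y$. There is a rational top form $\eta$ with $\ddiv\eta=\sum m_aG_a$ near $y$, and then $\eta/\prod z_a^{m_a}$ is a semi-invariant generator of $\omega_V$ at $o$. After shrinking, $V$ is Gorenstein.

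Let $\gamma$ be the automorphism multiplying $z_a$ by $e^{2\pi\sqrt{-1}\chi(G_a)}$, and apply Theorem \ref{thm:phase} to the groups $\langle\gamma\rangle$. The restriction $w$ of $w'$ to $\C(Y)$ is divisorial and $\Z$-valued. Moreover $A_Y(w)=A_V(w')$ and $w(G_a)=w'(z_a)\equiv\ell\chi(G_a)$. This proves the first claim. The second follows by applying the first to a sequence of putative counterexamples.
\end{proof}

The next lemma is a version of the countability argument in \cite[\S3]{Ope26a}.

\begin{lem}\label{lem:countable}
Let $\psi$ be a uniform limit of order functions. Let $\Sigma(\psi)$ be the set of limits of convergent sequences $\psi(w_j)$, where $w_j\in\Val$ and $\sup_jA_X(w_j)<\infty$. Then $\Sigma(\psi)$ is countable.
\end{lem}
\begin{proof}
Let $\psi_k$ be order functions converging to $\psi$. Choose a tower of resolutions $W_k$ of $X$ with simple normal crossings divisors $F_k$. We require that $F_k$ contains the exceptional locus over $X$ and the preimage of $F_{k-1}$, and that $\psi_k$ is the order function of a divisor supported on $F_k$.

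Let $r_k(w)$ be the retraction of $w$ to $(W_k,F_k)$, that is, the monomial valuation at the smallest stratum containing the centre of $w$ which agrees with $w$ on the components of $F_k$. It either lies in $\Val$ or is trivial, and all our functions are set to zero on the trivial valuation. Then $\psi_k\circ r_k=\psi_k$. By \cite[\S\S4--5]{JM12} we have $r_k\circ r_{k+1}=r_k$ and
$$A_X(r_k(w))\leq A_X(w),$$
with equality only if $r_k(w)=w$. The image $S_k$ of $r_k$ is countable, and it has finitely many elements below any given log discrepancy.

Now let $A_X(w_j)\leq C$. By a diagonal argument we may assume that, for each $k$, the sequence $r_k(w_j)$ is eventually equal to some $u_k\in S_k$. Then $u_k=r_k(u_{k+1})$, so the integers $A_X(u_k)$ are nondecreasing and at most $C$. Hence $u_k=u$ is constant for $k\gg0$. For $j\gg k\gg0$ we get $\psi_k(w_j)=\psi_k(u)$, and therefore
$$|\psi(w_j)-\psi(u)|\leq2C\|\psi-\psi_k\|.$$
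Thus $\Sigma(\psi)\subset\psi(\bigcup_kS_k)$.
\end{proof}

\begin{lem}\label{lem:izumi}
Let $X\dashrightarrow Y$ be an $\eps$-model and let $\theta$ be a $Y$-positive function. If $\theta(u)=0$ whenever $A_X(u)\leq C_n/\eps$, then $\theta=0$.
\end{lem}
\begin{proof}
Fix $w=m\ord_P\in\Val$ and a closed point $y$ in its centre on $Y$. By Lemma \ref{lem:phase} there is $u\in\Val$ centred at $y$ with $A_Y(u)\leq C_n$, and so $\theta(u)=0$.

On a resolution of $Y$ which contains $P$, pick a closed point $z\in P$ over $y$. Then $\ord_P\leq\ord_z$ on $\OO_{Y,y}$. By Izumi's theorem \cite{Izu85,Ree89} any two divisorial valuations centred at $y$ are linearly comparable. Hence there is a constant $c$ such that $w(\mathfrak a)\leq c\,u(\mathfrak a)$ for all nonzero ideals $\mathfrak a\subset\OO_Y$.

Let $E\geq0$ be a divisor on a resolution $q\colon W\to Y$ such that $-E$ is $q$-nef. Adding a small effective exceptional divisor whose negative is $q$-ample, we see that $E$ is a limit of effective $\Q$-divisors $E'$ with $-E'$ ample over $Y$. For $k$ sufficiently divisible, the ideal $q_*\OO_W(-kE')$ generates $\OO_W(-kE')$. Therefore $w(E)\leq c\,u(E)$. As $c$ does not depend on $E$, we obtain $0\leq\theta(w)\leq c\,\theta(u)=0$.
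\end{proof}

\section{Stabilisation}\label{sec:stab}

\begin{proof}[Proof of Theorem A]
We may assume $D\neq0$. Choose Cartier divisors $D_1,\dots,D_k$ whose classes form a basis of $V$, and write $D=\sum h_jD_j$. By minimality of $V$, the numbers $h_j$ are linearly independent over $\Q$.\\[2mm]
\emph{Step 1.}
I first show that there is a positive integer $r$ such that $rf_{i*}D_j$ is Cartier for all $i$ and $j$.

Assume not. Passing to a subsequence, there are closed points $y_i\in Y_i$ such that the subgroups $\Gamma_i\subset\Cl(\OO_{Y_i,y_i})$ generated by the $f_{i*}D_j$ have orders tending to infinity. Evaluation on these generators identifies $\mathrm{Hom}(\Gamma_i,\R/\Z)$ with a finite subgroup $T_i\subset\R^k/\Z^k$. We may assume that the $T_i$ converge in the Hausdorff metric to a closed subgroup $T$.

The group $T$ is infinite. Indeed, if $mT=0$, then for $i\gg0$ the subgroup $mT_i$ lies in a small neighbourhood of $0$ and so is trivial, which gives $|T_i|\leq m^k$. Therefore $T$ contains the image of a line $\R e$ with $0\neq e\in\Z^k$.

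Fix $t\in\R$ and choose $\chi_i\in T_i$ converging to $te$. Along a subsequence depending on $t$, Lemma \ref{lem:phase} gives $\ell\in\Z_{>0}$ and $w_i\in\Val$ with $A_{Y_i}(w_i)$ bounded. Then $A_X(w_i)$ is bounded as well, because the $f_i$ are $\eps$-models. Since $w_i(D_j)\in\Z$, we have
$$\phi_i(D_j)(w_i)\equiv-w_i(f_{i*}D_j)\equiv-\ell\chi_i(f_{i*}D_j)\pmod\Z.$$
The left hand side is bounded by (i). So we may assume that it converges, and its limit is $m_j-\ell te_j$ for some $m_j\in\Z$. By (ii),
$$\lim_i\psi(w_i)=\lim_i\phi_i(D)(w_i)=\sum h_jm_j-\ell t\sum h_je_j.$$
This number lies in the set $\Sigma(\psi)$ of Lemma \ref{lem:countable}, which is countable and independent of $t$. Also $\sum h_je_j\neq0$. Since there are only countably many choices of $\ell$ and of the $m_j$, the number $t$ lies in a fixed countable set. But $t$ was arbitrary, a contradiction.\\[2mm]
\emph{Step 2.}
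Let $u\in\Val$ satisfy $A_X(u)\leq C_n/\eps$. By Step 1 and (i), the numbers $\phi_i(D_j)(u)$ lie in a bounded subset of $\frac1r\Z$ which is independent of $i$ and $u$. Hence all the numbers $\phi_i(D)(u)$ lie in one finite set. By (ii) there is $i_0$, independent of $u$, such that $\phi_i(D)(u)=\psi(u)$ for $i\geq i_0$.

Now (iii) and Lemma \ref{lem:izumi} give $\phi_i(D)=\psi$ for $i\geq i_0$. For every $w\in\Val$ we then have $\sum h_j\phi_i(D_j)(w)=\psi(w)$. The numbers $\phi_i(D_j)(w)$ are rational, so they are determined by this equation. Thus $\phi_i|_V$ is independent of $i\geq i_0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By linearity there is $M$ such that $\|\phi_f(G)\|\leq M|G|$ for all $f\in\mcal F$ and all $G$. Assume that $\mcal F$ is infinite. Let $V\subset N^1(X)_\R$ be a rational subspace of maximal dimension with the following property: there is a sequence of distinct models $f_i\in\mcal F$ such that $\phi_i|_V$ is independent of $i$. The zero subspace has this property. By Remark \ref{rem:ample}, each $f_i$ is an ample model of some class $H_i$.

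At most one $H_i$ lies in $V$. Indeed, assume $H_i,H_j\in V$, and let $q_i$, $q_j$ be the morphisms from a common resolution to $Y_i$, $Y_j$. From $\phi_i(H_i)=\phi_j(H_i)$ we get $q_i^*f_{i*}H_i\equiv q_j^*f_{j*}H_i$. Hence every curve contracted by $q_j$ is contracted by $q_i$. The converse holds by symmetry, and so $f_i=f_j$.

Fix a rational complement $V'$ of $V$, and let $H_i'$ be the component of $H_i$ in $V'$. After rescaling the $H_i$ and passing to a subsequence, we may assume that $|H_i'|=1$ and that $H_i'$ converges to some $D\in V'$. Since the $\phi_i$ agree on $V$, Lemma \ref{lem:compare} gives
\begin{equation}\label{eq:monotone}
\phi_j(H_j')-\phi_i(H_j')=\phi_j(H_j)-\phi_i(H_j)\geq0
\end{equation}
for all $i$ and $j$. Therefore
$$\phi_j(D)-\phi_i(D)\geq-2M|H_j'-D|\,A_X.$$
Exchanging $i$ and $j$, we see that $\phi_i(D)$ is a Cauchy sequence. Let $\psi$ be its limit. For fixed $i$, the functions in \eqref{eq:monotone} converge to $\psi-\phi_i(D)$ as $j\to\infty$, so this function is $Y_i$-positive by Lemma \ref{lem:compare}.

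By Theorem A, the $\phi_i$ with $i\gg0$ agree on a rational subspace containing $D$. Since $D\notin V$, this contradicts the choice of $V$.
\end{proof}

\section{The pseudo-effective boundary}\label{sec:boundary}

Fix a very ample divisor $L$ on $X$. For a big class $D$, set
$$\sigma(D)(w)=\inf\{w(G):G\geq0,\ G\equiv D\},$$
and for a pseudo-effective class set $\sigma(D)=\lim_{t\downarrow0}\sigma(D+tL)$. The two definitions agree on big classes, and $\sigma(D+B)\leq\sigma(D)$ when $B$ is ample. For big $\Q$-divisors one may use $\Q$-linear equivalence in the infimum. A pseudo-effective class $D$ with $\sigma(D)=0$ is nef. For these facts see \cite{Nak04,ELMNP}.

\begin{lem}\label{lem:sigma}
Let $D$ be a pseudo-effective class and let $f$ be a model.
\begin{enumerate}
\item We have $\|\sigma(D)\|\leq D\cdot L^{n-1}$.
\item We have $\phi_f(D)\leq\sigma(D)$, with equality if and only if $f$ is a nef model of $D$.
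\end{enumerate}
\end{lem}
\begin{proof}
If $G\geq0$, then $\mult_xG\leq G\cdot L^{n-1}$ for all $x\in X$. Hence $w(G)\leq(G\cdot L^{n-1})A_X(w)$, and (1) follows.

If $G\geq0$ and $G\equiv D+tL$, then
\begin{equation}\label{eq:push}
0\leq w(f_*G)=w(G)-\phi_f(D)(w)-t\phi_f(L)(w).
\end{equation}
Taking the infimum over $G$ and letting $t\downarrow0$ gives the inequality in (2). Let $p\colon W\to X$ and $q\colon W\to Y$ resolve $f$, and write $p^*D=N+E$ with $N=q^*f_*D$.

Assume that $f$ is a nef model of $D$, and fix $w$ and $t>0$. The class $N+tp^*L$ is nef and big, so it contains effective divisors $G'$ with $w(G')$ arbitrarily small. The divisor $G'+E$ is effective and numerically trivial over $X$, so it is the pullback of an effective divisor in the class $D+tL$. Hence $\sigma(D+tL)(w)\leq w(E)$, which gives equality in (2).

Conversely, assume $\phi_f(D)=\sigma(D)$, so that $E\geq0$. Fix $w$. By \eqref{eq:push}, for small $t$ the class $N+tq^*f_*L$ contains an effective divisor whose order at $w$ tends to $0$ with $t$. If $B$ is ample on $W$, then so is $B-tq^*f_*L$ for small $t$. Thus $N+B$ is big and $\sigma(N+B)=0$ on $W$. It follows that $N$ is nef.
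\end{proof}

Next I need that $\sigma$ is lower semicontinuous uniformly in the valuation. The argument is the one used for $K_X$ in \cite[\S3]{Ope26a}, and the stabilisation of multiplier ideals goes back to \cite{Hac04}.

\begin{lem}\label{lem:uniform}
Let $D$ be pseudo-effective and let $s\in\Z_{>0}$. Then
$$\sigma(D')\geq\sigma(D)-\tfrac1sA_X$$
for every pseudo-effective class $D'$ sufficiently close to $D$.
\end{lem}
\begin{proof}
Choose $\Q$-divisors $D_k$ whose classes tend to $D$, such that $D_k-D$ and $D_k-D_{k+1}$ are ample. Then $\sigma(D_k)$ increases pointwise to $\sigma(D)$, and the asymptotic multiplier ideals $\mcal J_k=\mcal J(X,s\|D_k\|)$ decrease. I use their standard properties from \cite[Chapter 11]{Laz04}.

Let $P$ be a Cartier divisor such that $P-sD_1$ is ample. By Nadel vanishing and Castelnuovo--Mumford regularity, all the sheaves $\mcal J_k(K_X+nL+P)$ are globally generated. Their spaces of sections form a decreasing chain of finite dimensional vector spaces. Hence there is $k_0$ with $\mcal J_k=\mcal J_{k_0}$ for all $k\geq k_0$. For every $w\in\Val$ we have
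$$s\sigma(D_k)(w)-A_X(w)\leq w(\mcal J_k)\leq s\sigma(D_k)(w),$$
by the definition of multiplier ideals and by subadditivity, respectively. Letting $k\to\infty$ gives $\sigma(D)-\frac1sA_X\leq\sigma(D_{k_0})$. Finally, $\sigma(D_{k_0})\leq\sigma(D')$ as soon as $D_{k_0}-D'$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem C]
I verify the hypotheses of Theorem A with $\psi=\sigma(D)$. By Lemma \ref{lem:sigma}(2),
$$\sigma(D+B_i)=\phi_i(D+B_i)\leq\phi_i(D)+\sigma(B_i)\leq\sigma(D)+\sigma(B_i).$$
We have $\|\sigma(B_i)\|\to0$ by Lemma \ref{lem:sigma}(1). Lemma \ref{lem:uniform} now shows that both $\phi_i(D)$ and $\phi_i(D+B_i)$ converge uniformly to $\sigma(D)$. This gives (ii). It also gives (iii), by Lemma \ref{lem:compare} and because
$$\sigma(D)-\phi_i(D)=\lim_{j\to\infty}\big(\phi_j(D+B_j)-\phi_i(D+B_j)\big).$$

For (i), write $D=\sum a_kG_k$, where $a_k>0$ and the classes $G_k$ are rational and pseudo-effective. Their span contains the smallest rational subspace $V$ which contains $D$. So for each $G\in V$ there is $\delta>0$ such that both classes $D\pm\delta G$ are pseudo-effective. Then
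$$\pm\delta\phi_i(G)\leq\sigma(D\pm\delta G)-\phi_i(D),$$
and the right hand side has bounded norm.

By Theorem A we have $\phi_i(D)=\sigma(D)$ for $i\gg0$, and we conclude by Lemma \ref{lem:sigma}(2).
\end{proof}

This also proves Theorem \ref{thm:local}.

\section{Finiteness of models}\label{sec:finite}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that there are infinitely many distinct $\eps$-models $f_i$, where $f_i$ is an ample model of $D_i\in\mcal P$. We may assume that $D_i$ converges to some $D\in\mcal P$.\\[2mm]
\emph{Step 1.}
I claim that, after discarding finitely many indices, there are a constant $C$ and classes $B_i$ in a compact subset of the big cone such that
\begin{equation}\label{eq:lower}
\phi_i(B_i)\geq-CA_X.
\end{equation}
If $D$ is big, take $B_i=D_i$ and $C=0$.

Assume that $D$ is not big. Then $D_i\neq D$, since $D_i$ is big. Choose $c>0$ so small that, within distance $c$ of $D$, the polytope $\mcal P$ coincides with a cone with vertex $D$, and all its points other than $D$ are big. For $i\gg0$ write
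$$D_i=(1-\eta_i)D+\eta_iB_i,\qquad B_i\in\mcal P,\quad|B_i-D|=c,$$
where $\eta_i>0$ and $\eta_i\to0$. The $B_i$ lie in a compact set of big classes.

The class $D$ is rationally pseudo-effective, and $f_i$ is a nef model of $D+\frac{\eta_i}{1-\eta_i}B_i$. By Theorem C we may assume that every $f_i$ is a nef model of $D$. Lemma \ref{lem:compare} then gives
$$\phi_i(D)=\phi_1(D)\quad\text{and}\quad\phi_i(D_i)\geq\phi_1(D_i).$$
Because the first relation is an exact equality, we may subtract and divide by $\eta_i$. This yields $\phi_i(B_i)\geq\phi_1(B_i)$. The right hand side has bounded norm, and \eqref{eq:lower} follows.\\[2mm]
\emph{Step 2.}
Fix $G\in N^1(X)_\R$. There is $\delta>0$ such that $B_i\pm\delta G$ is big for all $i$. By Lemma \ref{lem:sigma} and \eqref{eq:lower},
$$\pm\delta\phi_i(G)\leq\sigma(B_i\pm\delta G)-\phi_i(B_i)\leq\big((B_i\pm\delta G)\cdot L^{n-1}+C\big)A_X.$$
Hence $\sup_i\|\phi_i(G)\|<\infty$, which contradicts Theorem B.
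\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), choose $0<\eps'<1$ such that $(X,\frac1{1-\eps'}\Delta)$ is klt. If $(Y,\Delta_Y)$ occurs in a $(K_X+\Delta)$-MMP, then
$$A_Y\geq A_{Y,\Delta_Y}\geq A_{X,\Delta}\geq\eps'A_X,$$
so Theorem \ref{thm:main} applies with $\eps'$. No model occurs twice in one MMP, since each step increases some discrepancy and decreases none. The last claim now follows from Remark \ref{rem:ample}.

For (2), assume that the program is infinite, and let $H$ be the scaling divisor. Its models $f_i$ are distinct, since each step increases $\phi_i(D)$. Each $f_i$ is a nef model of $D+\lambda_iH$, where $0<\lambda_i\leq\lambda_0$. Let $\mcal Q$ be a polytope of ample classes containing $2\lambda_0H$ in its interior, and let $\mcal P'$ be the convex hull of $D$ and $D+\mcal Q$. Every point of $\mcal P'$ other than $D$ is big, and $D+\lambda_iH$ is an interior point. By Remark \ref{rem:ample} each $f_i$ is an ample model of a class in $\mcal P'$, which contradicts Theorem \ref{thm:main}.

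For (3), let $f_1,\dots,f_m$ be the models given by Theorem \ref{thm:main}, and let $\mcal P_j$ be the set of classes in $\mcal P$ of which $f_j$ is a nef model. These sets are closed and their union is dense, so they cover $\mcal P$. I claim that
$$\mcal P_j=\{D\in\mcal P:\phi_j(D)\geq\phi_k(D)\text{ for all }k\}.$$
One inclusion is Lemma \ref{lem:compare}. For the other, choose $k$ with $D\in\mcal P_k$. The same lemma gives $\phi_j(D)=\phi_k(D)$, so $f_{j*}D$ and $f_{k*}D$ have the same pullback and $D\in\mcal P_j$. On a common resolution of $f_1,\dots,f_m$, the displayed conditions are finitely many rational linear inequalities.
\end{proof}

\section{An example}\label{sec:example}

The construction below combines families of rational surfaces with infinitely many special fibres, in the spirit of \cite{Les14}, with the projective bundle trick of \cite{Cut86}.

\begin{pro}\label{pro:example}
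There exist a smooth projective fourfold $X$, a polytope $\mcal P\subset N^1(X)_\R$ spanned by four effective Cartier divisors, and $\eps>0$, such that infinitely many small $\eps$-models of $X$ are ample models of classes in $\mcal P$.
\end{pro}
\begin{proof}
\emph{Step 1.}
I first construct a threefold with infinitely many disjoint flopping curves.

Let $C\subset\PP^2$ be a smooth cubic. Choose points $p_1,\dots,p_8\in C$ which, together with $\OO_C(1)$, are linearly independent in $\Pic C$. Let $S$ be the blowup of these points, and identify $C$ with its proper transform. Let $W$ be the blowup of $S\times C$ along the diagonal of $C\times C$, and let $T$ be the proper transform of $C\times C$.

The fibre $W_b$ of $W\to C$ is the blowup of $S$ at $b$. Its Picard group is the usual lattice with basis $h,e_1,\dots,e_9$. The curve $T_b\simeq C$ is anticanonical, and its class $\delta$ is nef with $\delta^2=0$. Hence every negative curve on $W_b$ is a $(-1)$-curve or a $(-2)$-curve. The lattice $\delta^\perp/\Z\delta$ is negative definite. The kernel of $\Pic W_b\to\Pic T_b$ meets $\Pic S$ trivially, so it has rank at most one. In particular $W_b$ contains at most one $(-2)$-curve, and the class of such a curve is not orthogonal to $e_9$.

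Let $\gamma\in\delta^\perp$ satisfy $\gamma^2=-2$ and $\gamma\cdot e_9\neq0$. The map $b\mapsto\gamma|_{T_b}$ from $C$ to $\Pic^0C$ is \'etale and surjective. Let $b$ be a zero of this map. Then one of $\pm\gamma$ is effective on $W_b$. Otherwise Riemann--Roch gives $H^1(\gamma)=0$, and then $H^1(\OO_{T_b})$ injects into $H^2(\gamma+K_{W_b})=0$, which is absurd. This effective divisor contains a $(-2)$-curve $R$, and $R$ has class $\pm\gamma$ by the bound on the rank.

The curve $R$ does not deform to first order over $C$. Indeed, such a deformation would be disjoint from $T$, and the \'etale map above would have zero derivative at $b$. Hence $N_{R/W}\simeq\OO(-1)^{\oplus2}$.

Let $D$ be the divisor $e_1-e_2$ on $W$. By definiteness, $|D\cdot R|\leq2$ for every $(-2)$-curve $R$ in a fibre. For each $m\geq1$ the class $D+m\delta$ has positive degree against $h$, so it is represented by such a curve, with $D\cdot R=-2$.\\[2mm]
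\emph{Step 2.}
Let $L$ be very ample on $W$ and let $F$ be a fibre. Fix $t=3/k$, where $k$ is a positive integer not divisible by $3$. Then $D+tL$ has nonzero degree on every $(-2)$-curve in a fibre. Let $\mcal R_t$ be the set of those on which the degree is negative. They satisfy $L\cdot R<2/t$, so $\mcal R_t$ is finite, and by Step 1 its size tends to infinity as $t\to0$.

Put $P=tL+MT+M'F$ with integers $M'\gg M\gg0$. Then $P$ is ample. I claim that $P+D$ is ample on the Atiyah flop $W'$ of $W$ along the curves in $\mcal R_t$.

A class $e$ with $e^2=-1$ and $e\cdot\delta=1$ has the form
$$e=e_9+x-(\tfrac12x^2+e_9\cdot x)\delta,$$
where $x$ lies in a fixed complement of $\Z\delta$ in $\delta^\perp$. Hence $(D+tL)\cdot e$ is bounded below. So for $M\gg0$ the class $\lambda=(P+D)|_{W_b}$ satisfies $\lambda\cdot\delta>0$, $\lambda^2>0$, and $\lambda\cdot e>0$ for all such $e$. Flopping a curve $R\subset W_b$ leaves the fibre unchanged and replaces $\lambda$ by its reflection in $R$. This preserves the three conditions and makes the degree on $R$ positive. By the Nakai--Moishezon criterion $P+D$ is ample on every fibre of $W'\to C$, and the claim follows for $M'\gg0$.\\[2mm]
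\emph{Step 3.}
Let $X=\PP_W(\OO\oplus\OO(D))$, and denote divisors on $W$ and their pullbacks by the same letters. There are disjoint sections $W_0$ and $W_\infty$ with $W_0|_{W_0}\sim D$ and $W_0\sim W_\infty+D$. Let $\mcal P$ be the polytope spanned by $W_0$, $L$, $T$ and $F$. The divisor
$$H=W_0+P\sim_\Q W_\infty+(P+D)$$
is a positive multiple of a class in $\mcal P$. By Step 2 its stable base locus is contained in the union of the curves $R\in\mcal R_t$, viewed in $W_0$. The same holds for all nearby classes, and hence for the augmented base locus of $H$.

An analytic neighbourhood of such a curve $R$ in $X$ is isomorphic to a neighbourhood of the zero section in $\OO(-1)^{\oplus2}\oplus\OO(-d)$, where $d=-D\cdot R\in\{1,2\}$. The toric flip of this bundle replaces $R$ by $\PP(1,1,d)$. Performing it along all $R\in\mcal R_t$ gives a small map $X\dashrightarrow Y_t$ to a Moishezon space with quotient singularities.

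Since $H\cdot R<0$, the transform of $H$ is ample on each $\PP(1,1,d)$. It is big on every other subvariety, by the description of the augmented base locus. Thus it is nef and has positive top self-intersection on every subvariety, so it is ample by \cite[3.11]{Kol90}. Hence $Y_t$ is projective and is an ample model of $H$.

The flips are disjoint and have only two analytic types, so $A_{Y_t}\geq\eps A_X$ with $\eps$ independent of $t$. Since $\mcal R_t$ grows without bound, there are infinitely many distinct $Y_t$.
\end{proof}

\appendix

\section{History and what remains}

The appendix of \cite{Laz09} singles out existence of flips, termination of flips and abundance as the main problems of the theory. Klt flips exist by \cite{BCHM}, and proofs of existence of minimal models and of abundance have now been announced in \cite{Ope26a,Ope26b}. Termination with scaling has been extended to K\"ahler pairs in \cite{HW26}.

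Termination of an arbitrary sequence of flips is known for klt pairs with $\Delta$ or $K_X+\Delta$ big \cite{Has26}, and has been announced for fourfolds with rational boundary \cite{Ope26c}. In general, Shokurov \cite{Sho04} reduced it to lower semicontinuity and the ascending chain condition for minimal log discrepancies. The first of these is the subject of \cite{Lan26}, and the second is open as far as I know.

Corollary \ref{cor:main}(1) restricts where an infinite sequence could lie. Its ample classes must leave every compact subset of the big cone. They also cannot approach a rational point of the boundary inside the convex hull of that point and such a compact set. Two possibilities are not excluded. The classes could converge to a point which is not rationally pseudo-effective, or they could approach the boundary tangentially.

Proposition \ref{pro:example} shows that finiteness does fail for $\eps$-models in the second case. The modifications used there are $K_X$-positive, so they do not contradict termination. They do show that a proof in this case must use more about flips than the inequality $A_Y\geq\eps A_X$.

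\end{document}
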